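\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,array}

\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\hh}{\widehat{h}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\tors}{{\operatorname{tors}}}
\newcommand{\new}{{\operatorname{new}}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
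\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}
\begin{document}

\title[Divisors of small degree on a cyclic cover]
{Divisors of small degree on a cyclic cover and the
uniform boundedness and Lang--Silverman conjectures}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove the uniform boundedness conjecture for torsion and the
Lang--Silverman conjecture for two kinds of divisor classes: those given
by an unramified point of a cyclic cover of the projective line of degree
at least three, and those given by an effective divisor of small degree
on a superelliptic curve. No curve is excluded, and the bound for the
order of a torsion class is polynomial in the degree of the ground field.
Both statements follow from one inequality over $\overline{\mathbb Q}$:
a bounded multiple of such a class lies in an abelian subvariety whose
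Faltings height is bounded linearly by the N\'eron--Tate height of the
class.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a curve of genus $g\ge 2$ over a number field $L$ of degree
$d$, and let $J$ be its Jacobian. We write $h(J)$ for the stable Faltings
height and $\hh$ for the N\'eron--Tate height of the principal
polarization. The \emph{uniform boundedness conjecture} predicts that the
order of a torsion point $a\in J(L)$ is bounded in terms of $g$ and $d$.
The \emph{Lang--Silverman conjecture} \cite{Silverman}, in the form that
is uniform in the degree, predicts that
\begin{equation}\label{eq:LS}
\hh(a)\ge c(g,d)\max\{1,h(J)\},\qquad c(g,d)>0,
\end{equation}
whenever $a\in J(L)$ generates a Zariski dense subgroup of $J$. Both are
open for every $g\ge2$.

We do not prove them for the whole group $J(L)$. We prove them for the
classes that are represented by few points on a cyclic cover of $\P^1$.
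By a \emph{superelliptic curve of type $(n,m)$} we mean a curve
$y^n=f(x)$, where $n\ge3$ and $f$ is a separable polynomial of degree
$m\ge 2$ prime to $n$. It has genus $(n-1)(m-1)/2$ and one point $O$ at
infinity. Let $p$ be the least prime factor of $n$, and put
\begin{equation}\label{eq:k}
k(n,m):=\max\Bigl\{1,\ m-\fl{m/p}-\fl{2m/p},\ \fl{n/m}\Bigr\},
\qquad
\ell:=n\fl{m/2}-m-1.
\end{equation}
We call a class $a\in J(\Qb)$ \emph{admissible} if, over $\Qb$, it has
one of the following forms.
\begin{itemize}
\item[(I)] $a=[(2g-2)P-K_X]$, where $X$ has a cyclic group of
automorphisms $G$ with $X/G\cong\P^1$ and the orbit $GP$ has at least
three points.
\item[(II)] $a=[P_1+\dots+P_k-kO]$, where $X$ is superelliptic of type
$(n,m)$, the points $P_\alpha$ are arbitrary, and $k\le k(n,m)$.
\item[(III)] $a=[P_1+\dots+P_k-kO]$, where $X$ is superelliptic of type
$(n,m)$ with $n\ge5$ prime, and the $P_\alpha\neq O$ impose $k$
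independent conditions on the span of the monomials $x^iy^j$ with
$ni+mj\le\ell$.
\end{itemize}
Thus (II) is the entire Brill--Noether locus $W_k$ for $k=k(n,m)$. On
every curve to which it applies, (III) covers a dense open subset of
$W_k$ as long as $k$ does not exceed the number $\nu(n,m)$ of these
monomials. This number is asymptotic to $g/4$ when $n$ and $m$ both tend
to infinity. Here are some values.
\[
\extrarowheight3pt
\begin{array}{c|cccccc}\hline\hline
(n,m)    &(3,4)&(5,4)&(7,3)&(5,101)&(23,24)&(101,4)\\ \hline
g        &3&6&6&200&253&150\\
k(n,m)   &1&3&3&41&21&25\\
\nu(n,m) &-&3&2&40&66&75\\ \hline\hline
\end{array}
\]

Our main result is the following theorem, which is proved in
\S\S\ref{sect:height}--\ref{sect:end}.

\begin{theorem}\label{thm:main}
There are positive constants $C(g)$ and $c(g,d)$ with the following
property. Let $X$ be a curve of genus $g\ge2$ over a number field $L$ of
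degree $d$, and let $a\in J(L)$ be admissible.
\begin{enumerate}
\item If $a$ is torsion, then its order is at most $C(g)\,d^{C(g)}$.
\item If $\Z a$ is Zariski dense in $J$, then \eqref{eq:LS} holds.
\end{enumerate}
\end{theorem}

The first case of interest is that of a point $P$ on a Picard curve
$y^3=f(x)$ with $\deg f=4$. The dependence on $d$ in (1) cannot be
removed, because for cyclic triple covers of any genus every large order
occurs over $\Qb$ (Proposition \ref{prop:orders}). Both parts of Theorem
\ref{thm:main} come from an inequality that does not involve the field of
definition.

\begin{theorem}\label{thm:height}
For every $g\ge2$ there are an integer $M\ge1$ and a real number $C\ge1$
with the following property. For every curve $X$ of genus $g$ over $\Qb$
and every admissible $a\in J(\Qb)$, there is an abelian subvariety
$B\subset J$ such that
\begin{equation}\label{eq:main}
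Ma\in B\qquad\text{and}\qquad h(B)\le C\bigl(1+\hh(a)\bigr).
\end{equation}
\end{theorem}

Let us compare these statements with what is known. For elliptic curves,
uniform boundedness is due to Mazur \cite{Mazur} over $\Q$ and to Merel
\cite{Merel} in general. In higher dimension, Silverberg \cite{SilCM}
treated complex multiplication, and Cadoret and Tamagawa \cite{CT}
bounded the torsion at a fixed prime in a one-parameter family. David
\cite{David} and Pazuki \cite{Pazuki} obtained \eqref{eq:LS} under
hypotheses at the archimedean places. Looper and Yap recently proved both
conjectures over function fields of characteristic zero. Gao and Gu
\cite{GG} give an account of that work and a second proof, and they treat
number fields under a conjecture of Szpiro type.

Torsion points lying on a cyclic cover have been determined for
particular curves and for generic ones \cite{Arul,CTT}, and those of
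small order are studied by Bekker and Zarhin \cite{BZ}. The uniform
Bogomolov theorem \cite{DGH,Kuhne,Yuan} bounds the \emph{number} of
points of small height on a curve. It gives no bound for their orders and
no lower bound for their heights.

The closest earlier result is the height inequality of Dimitrov, Gao and
Habegger \cite{DGH}, on which our proof rests. Together with Gao's
criterion for non-degeneracy \cite{Gao}, it yields inequalities like
\eqref{eq:main} outside an unspecified proper closed subset of a moduli
space; Gao and Zhang \cite{GZ} follow such a strategy for Ceresa cycles.
To remove the exceptional subset, one has to control every subvariety of
the moduli space, whatever its monodromy. That is the contribution of
this paper.

The proof goes as follows. In \S\ref{sect:height} we reduce Theorem
\ref{thm:height} to a statement about holomorphic families $(X_t,D_t)$ in
which the divisor $D_t$ has constant Betti coordinates: we must show that
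$D_t$ is built from pull-backs of divisors on curves that do not move. In
\S\ref{sect:forms} we attach to such a family a closed logarithmic
$1$-form $\Omega$ on its total space, and we split $\Omega$ into
eigenforms $\Omega_\chi$ for the covering group. In \S\ref{sect:wedge} we
show that certain $2$-forms, such as $\Omega_\chi\wedge\Omega_\psi$, have
too many zeros to be non-zero. For example, in case (I) the form
$\Omega_\chi\wedge\Omega_{\chi^{-1}}$ produces a differential on $\P^1$
whose only possible singularity is one simple pole. The argument of
Castelnuovo and de Franchis then supplies the fixed curves. For a double
cover one has $\chi=\chi^{-1}$, and the method gives nothing.

The final section \S\ref{sect:compl} shows that several features of the
theorems are necessary. It also applies them to the polynomial Pell
equation for $n$-th roots (Corollary \ref{cor:pell}).

\subsection*{Notation and convention}
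Curves are smooth, projective and geometrically connected, and an affine
equation stands for its smooth projective model. We regard $\Qb$ as a
subfield of $\C$. The Faltings height of the zero abelian variety is $0$.
The support of a divisor $D$ is written $|D|$.

The letter $\Delta$ denotes an open disc with coordinate $t$. To
\emph{shrink} $\Delta$ is to replace it by a smaller disc inside it, with
any centre. An \emph{arc} in a variety $T$ is a holomorphic map
$\Delta\to T(\C)$. If $T$ is irreducible and defined over $\Qb$, a point
of $T(\C)$ is \emph{generic} if it lies on no proper closed subvariety
defined over $\Qb$. Generic points are dense in $T(\C)$. If an arc passes
through one of them, then it takes generic values for all but countably
many $t$.

\section{Rigid sections and a height inequality}\label{sect:height}

In this section $T$ is a variety over $\Qb$, $\cA\to T$ is a polarized
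abelian scheme, and $s$ is a section of $\cA$. We give an analytic
condition on $s$ that implies \eqref{eq:main} in every fibre.

\subsection{Betti coordinates}
Suppose that $T$ is smooth. Over a simply connected open subset of
$T(\C)$ the spaces $H_1(\cA_t,\R)$ are identified with one another. We
may write $s(t)=\exp\beta(t)$ with a real analytic function
\[
\beta(t)\in\Lie\cA_t=H_1(\cA_t,\R),
\]
called the \emph{Betti map} of $s$ (see \cite{ACZ,DGH}). The same
definition applies to a section of a holomorphic family of abelian
varieties over $\Delta$. We call such a section \emph{flat} if its Betti
map is constant. Torsion sections are flat, and flatness is preserved by
sums and by homomorphisms. A section is flat if some positive multiple of
it is flat.

\begin{lemma}\label{lem:arc}
Let $T$ be smooth and irreducible, and suppose that the Betti map of $s$
has rank less than $2\dim T$ everywhere. Then through every point of some
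non-empty open subset of $T(\C)$ there is a non-constant arc along which
$s$ is flat.
\end{lemma}

\begin{proof}
On the open set where the rank is maximal, the fibres of $\beta$ are real
submanifolds of positive dimension. They are also complex analytic, since
the equation $\beta(t)=\beta_0$ says that two holomorphic sections of
$\Lie\cA$ agree. Hence they contain arcs through each of their points.
\end{proof}

Let $\mathfrak A\to\mathbb A$ be the universal family over the moduli
space of principally polarized abelian varieties of a given dimension
with level three structure. For $z\in\mathfrak A$ we write $A_z$ for the
fibre that contains $z$. Over a subvariety $Z\subset\mathfrak A$, the
family $(A_z)_{z\in Z}$ has the tautological section $z\mapsto z$.

\begin{theorem}[{\cite[Theorems 1.6 and B.1]{DGH}}]\label{thm:DGH}
Let $Z\subset\mathfrak A$ be an irreducible closed subvariety over $\Qb$.
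Suppose that the Betti map of the tautological section has rank $2\dim Z$
at some smooth point. Then there are a dense Zariski open subset
$U\subset Z$ and a constant $C$ such that
\[
h(A_z)\le C\bigl(1+\hh(z)\bigr)\qquad\text{for all }z\in U(\Qb).
\]
\end{theorem}

In \cite{DGH} the left side is the Weil height of the image of $z$ in a
projective embedding of $\mathbb A$. The Faltings height is bounded above
by a linear function of that height \cite[\S3]{Faltings}, which gives the
form stated here.

\subsection{Rigid sections}
From now on $T$ is arbitrary.

\begin{definition}\label{def:rigid}
The section $s$ is \emph{rigid} if the following holds for every arc in
$T$ along which $s$ is flat. After shrinking $\Delta$, there is a complex
abelian variety $A_0$ such that, for each $t\in\Delta$, some positive
multiple of $s(t)$ lies in the image of a homomorphism $A_0\to\cA_t$.
\end{definition}

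Rigidity is preserved under pull-back by any morphism $T'\to T$.

\begin{proposition}\label{prop:rigid}
If $s$ is rigid, then there are $M\ge1$ and $C\ge1$ such that, for every
$t\in T(\Qb)$, some abelian subvariety $B\subset\cA_t$ satisfies
\[
Ms(t)\in B\qquad\text{and}\qquad h(B)\le C\bigl(1+\hh(s(t))\bigr).
\]
\end{proposition}

\begin{proof}
By Noetherian induction, it is enough to assume $T$ irreducible and to
prove the assertion on a dense open subset. We may also pass to a finite
\'etale cover of that subset.

In the geometric generic fibre, let $B_0$ be the identity component of
the Zariski closure of $\Z s$. Choose $M\ge 1$ with $Ms\in B_0$. If
$B_0=0$, we take $B=0$. Otherwise we choose an isogeny onto $B_0$ from a
principally polarized abelian variety, together with a preimage of $Ms$.
After spreading out, we may assume that $T$ is smooth and carries
\begin{itemize}
\item a principally polarized abelian scheme $\cB$ with level three
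structure,
\item a homomorphism $\iota:\cB\to\cA$ whose kernel is finite of constant
order and whose generic image is $B_0$,
\item a section $s'$ of $\cB$ with $\iota s'=Ms$.
\end{itemize}
Let $Z\subset\mathfrak A$ be the closure of the image of the classifying
map $t\mapsto(\cB_t,s'(t))$.

We claim that $Z$ satisfies the hypothesis of Theorem \ref{thm:DGH}.
Suppose that it does not, and apply Lemma \ref{lem:arc} to the smooth
locus of $Z$. Choose a generic point $t_0\in T(\C)$ that maps into the
open set given by the lemma. The map $T\to Z$ is a submersion at $t_0$,
so the arc given by the lemma lifts, near its base point, to an arc in
$T$ through $t_0$. Along this arc $s'$ is flat, and therefore so is $s$.
The induced arc in $\mathbb A$ is not constant, because a flat section of
a constant family is constant.

Take $A_0$ as in Definition \ref{def:rigid}. For all but countably many
$t\in\Delta$ the corresponding point of $T$ is generic. For such $t$,
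the variety $\iota(\cB_t)$ is the identity component of the closure of
$\Z s(t)$, so it lies in the image of $A_0$. Hence $\cB_t$ is isogenous
to an abelian subvariety of $A_0$. Only countably many points of
$\mathbb A(\C)$ have this property. The arc in $\mathbb A$ thus takes one
value uncountably often, so it is constant. This contradiction proves the
claim.

Theorem \ref{thm:DGH} now gives $h(\cB_t)\le C'(1+\hh(s'(t)))$ on a dense
open subset of $T$. Let $\lambda$ and $\lambda'$ be the polarizations of
$\cA$ and $\cB$. For some $N$, the class $N\iota^*\lambda-\lambda'$ is
ample on every fibre. Therefore $\hh(s'(t))\le NM^2\,\hh(s(t))$. Finally,
$B:=\iota(\cB_t)$ contains $Ms(t)$ and satisfies
$h(B)\le h(\cB_t)+\frac12\log\#\ker\iota$.
\end{proof}

\section{Logarithmic forms on a family of curves}\label{sect:forms}

In this section and the next, $\cX\to\Delta$ is a proper holomorphic
submersion whose fibres $X_t$ are complex curves. We fix a divisor $D$ on
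$\cX$ that is a $\Z$-linear combination of disjoint sections, and whose
restriction $D_t$ to $X_t$ has degree zero. We assume that $D$ is
\emph{flat}, meaning that $t\mapsto[D_t]$ is a flat section of the
relative Jacobian.

\begin{definition}\label{def:fixed}
Let $E$ be a $\Q$-linear combination of sections. We say that $E$
\emph{comes from a fixed curve} if there are a curve $Y$ and, for each
$t$, a non-constant map $\varphi_t:X_t\to Y$ such that
$E_t\in\varphi_t^*\Div^0(Y)\otimes\Q$.
\end{definition}

Our aim is to write $D$ as a finite sum of divisors that come from fixed
curves $Y_1,Y_2,\dots$. The condition of Definition \ref{def:rigid} then
holds with $A_0=\prod_i\Jac(Y_i)$.

\subsection{The closed form attached to a flat divisor}

\begin{lemma}\label{lem:Omega}
After shrinking $\Delta$, there is a closed holomorphic $1$-form $\Omega$
on $\cX\setminus|D|$ with the following property. If $z=0$ is a local
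equation of a section that has coefficient $c$ in $D$, then
$\Omega-c\,dz/z$ is holomorphic along that section.
\end{lemma}

\begin{proof}
We may assume $D\neq0$. Put $\Sigma=|D|$. The groups
$H_1(X_t,\Sigma_t;\R)$ form a constant local system. Choose a constant
integral class in it with boundary $D$, and subtract from it the
corresponding value of the Betti map, which is constant. We obtain a
constant class $\xi$ with boundary $D$ that annihilates
$H^0(X_t,\Omega^1)$ for every $t$.

Lefschetz duality identifies $H_1(X_t,\Sigma_t;\C)$ with
$H^1(X_t\setminus\Sigma_t,\C)$. We normalize it so that boundaries
correspond to residues. Under this identification the annihilator of
$H^0(X_t,\Omega^1)$ is $H^0(X_t,\Omega^1(\Sigma_t))$. Indeed, the pairing
of a differential $\omega$ in the latter space with a holomorphic
differential is a multiple of $\sum_{P\in\Sigma_t}\Res_P(F_P\omega)$,
where $F_P$ is the local primitive of the holomorphic differential that
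vanishes at $P$. This sum is zero, and the two spaces have the same
dimension.

Hence $\xi$ is the class of a unique
$\omega_t\in H^0(X_t,\Omega^1(\Sigma_t))$, and the residue divisor of
$\omega_t$ is $D_t$. These spaces form a holomorphic subbundle of the
cohomology bundle, so $\omega_t$ depends holomorphically on $t$. Choose a
section $Q$ disjoint from $\Sigma$, and put
$u(P)=\int_{Q(t)}^P\omega_t$ for $P\in X_t\setminus\Sigma_t$. This is a
multivalued holomorphic function on $\cX\setminus\Sigma$. Its branches
differ by constants, because the periods of $\omega_t$ do not depend on
$t$. So $\Omega:=du$ is single-valued and closed.

Near a section $z=0$ we have $\omega_t=c\,dz/z+w(z,t)\,dz$ with $w$
holomorphic. Then $u-c\log z-\int_0^zw\,dz$ is a holomorphic function of
$t$ alone, which proves the last assertion.
\end{proof}

We fix such a form $\Omega$.

\subsection{Dependent functions}
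The next lemma and Proposition \ref{prop:CdF} are the classical argument
of Castelnuovo and de Franchis, carried out over a disc. See \cite{Bauer}
for its logarithmic version on algebraic varieties.

\begin{lemma}\label{lem:dependent}
Let $v$ and $w$ be meromorphic functions on $\cX$ whose polar divisors
contain no fibre. Suppose that $dv\wedge dw=0$ and that every restriction
$v_t$ is non-constant. Then there is a curve $Y$ such that, for each $t$,
the subfield $\C(v_t,w_t)$ of $\C(X_t)$ is isomorphic to $\C(Y)$ over
$\C$.
\end{lemma}

\begin{proof}
Fix $t_0$, and let $F$ be an irreducible polynomial with
$F(v_{t_0},w_{t_0})=0$. Near a general point of $X_{t_0}$, the functions
$v$ and $t$ are local coordinates and $w$ is holomorphic. The hypothesis
says that $w$ is a function of $v$ alone there. Hence $F(v,w)$ vanishes
on an open subset of $\cX$, and so on all of $\cX$. We take for $Y$ the
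curve $F=0$.
\end{proof}

\subsection{Action of a cyclic group}\label{sect:action}
Suppose that a cyclic group $G$ of order $n$ acts on $\cX$ over $\Delta$,
faithfully on each fibre. After shrinking $\Delta$, any two translates of
components of $D$ are equal or disjoint.

A function, form or complex divisor $v$ has \emph{type} $\chi$ if
$\gamma^*v=\chi(\gamma)v$ for all $\gamma\in G$. The component of type
$\chi$ of an arbitrary $v$ is
\[
v_\chi:=\frac1n\sum_{\gamma\in G}\chi(\gamma)^{-1}\gamma^*v .
\]
The form $\Omega_\chi$ is closed and has logarithmic poles, with residue
divisor $D_\chi$. In particular, it is holomorphic outside $|D_\chi|$.

If $\chi$ is faithful, then the support of a divisor of type $\chi$ is a
union of free orbits. The divisors $D_\chi$ with $\chi$ faithful are
permuted transitively by the action of $\Aut(\C)$ on coefficients. So
they all have the same support, and their sum $D^\new$ has rational
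coefficients.

\begin{proposition}\label{prop:CdF}
Let $\chi\ne\psi$ be faithful characters of $G$. Suppose that
$D_\chi\ne0$ and $\Omega_\chi\wedge\Omega_\psi=0$. Then there are a curve
$Y$ and non-constant maps $\varphi_t:X_t\to Y$ with the following
properties.
\begin{enumerate}
\item The map $\varphi_t$ is equivariant for a faithful action of $G$ on
$Y$, and $(D_\chi)_t$ is the pull-back of a divisor of type $\chi$.
\item We have $D^\new_t\in\varphi_t^*\Div^0(Y)\otimes\Q$. Thus $D^\new$
comes from a fixed curve.
\end{enumerate}
\end{proposition}

\begin{proof}
The forms $\Omega_\chi$ and $\Omega_\psi$ have non-zero residues, so they
restrict to non-zero differentials on every fibre. Write
$\Omega_\chi=v\,\Omega_\psi$. The function $v_t$ is non-zero and has the
non-trivial type $\chi\psi^{-1}$, so it is not constant.

As both forms are closed, we have $dv\wedge\Omega_\psi=0$. Hence
$\Omega_\psi=w\,dv$ for a meromorphic function $w$ with no fibre among
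its poles, and $dw\wedge dv=0$. Lemma \ref{lem:dependent} gives a curve
$Y$ and maps $\varphi_t$ corresponding to the subfields $\C(v_t,w_t)$.

These subfields are stable under $G$, since $v$ and $w$ are
eigenfunctions. The action on them is faithful, since $vw$ has type
$\psi$. On $X_t$ the form $\Omega_\chi=vw\,dv$ is the pull-back of a
differential of type $\chi$ on $Y$. Taking residues gives (1).

The space $\varphi_t^*\Div(Y)\otimes\C$ is stable under $\Aut(\C)$. It
therefore contains $D^\new_t$, which is rational and of degree zero. This
gives (2).
\end{proof}

\section{Computation of the wedge products}\label{sect:wedge}

We keep the notation of \S\ref{sect:action} and assume that
$X_t/G\cong\P^1$. Then every $G$-invariant divisor of degree zero comes
from the fixed curve $\P^1$. Wedge products of $1$-forms along a fibre
are a familiar tool in the study of normal functions; see the adjoint
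forms of Collino and Pirola \cite{CP}. What we exploit here is the zeros
that the group action forces on them.

\subsection{Arbitrary cyclic covers}
Let $b_1,\dots,b_r\in\P^1$ be the branch points of a fibre $X_t$, and let
$n_1,\dots,n_r$ be their ramification indices. At a point above $b_i$,
the orders of the non-zero functions of type $\chi$ form one residue
class modulo $n_i$. We write its least non-negative member as
$n_i\,a_i(\chi)$, and we put
\[
\delta(\chi):=\sum_{i=1}^r a_i(\chi).
\]
This number does not depend on $t$. If $\chi$ is faithful, then
$0<a_i(\chi)<1$ and $a_i(\chi^{-1})=1-a_i(\chi)$. Hence
\begin{equation}\label{eq:conj}
\delta(\chi)+\delta(\chi^{-1})=r .
\end{equation}

\begin{proposition}\label{prop:wedge}
Let $\chi$ and $\psi$ be faithful characters, and suppose that $|D_\chi|$
consists of $k$ orbits. If
\begin{equation}\label{eq:range}
k\le\delta(\chi)+\delta(\psi)-r+1,
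\end{equation}
then $\Omega_\chi\wedge\Omega_\psi=0$.
\end{proposition}

\begin{proof}
Fix $t$. Along $X_t$ we write
$\Omega_\chi\wedge\Omega_\psi=\eta\wedge dt$, where $\eta$ is a
meromorphic differential on $X_t$. Both factors have logarithmic poles.
So $\eta$ has at most simple poles at the $nk$ points of $|D_\chi|$ on
$X_t$, and it has no other poles.

Consider a point above $b_i$, with stabilizer $I$. Choose local
coordinates $(z,t)$ in which $I$ acts on $z$ by a character. Near this
point $\Omega_\chi$ is closed and holomorphic, so $\Omega_\chi=du_\chi$.
By averaging we may assume that $u_\chi$ has type $\chi|_I$. Then
$u_\chi$ is divisible by $z^{n_ia_i(\chi)}$. The same holds for $\psi$.
Consequently $\eta$ vanishes to order at least
$n_i(a_i(\chi)+a_i(\psi))-1$ at each of the $n/n_i$ points above $b_i$.

If $\eta\neq0$, it follows that
\[
\deg\eta\ \ge\ n\bigl(\delta(\chi)+\delta(\psi)\bigr)
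-\sum_i\frac n{n_i}-nk .
\]
The Riemann--Hurwitz formula gives $\deg\eta=n(r-2)-\sum_in/n_i$.
Therefore $k\ge\delta(\chi)+\delta(\psi)-r+2$, which contradicts
\eqref{eq:range}.
\end{proof}

\begin{corollary}\label{cor:onepoint}
Let $P$ be a section whose orbit has at least three points on every
fibre. If $D=nP-\sum_{\gamma\in G}\gamma P$ is flat, then, after
shrinking $\Delta$, it comes from a fixed curve.
\end{corollary}

\begin{proof}
We may assume that the stabilizer $H$ of $P(t)$ is constant. Let
$q:\cX\to\cX/H$ be the quotient map. Then $D=q^*D'$, where $D'$ is the
divisor formed in the same way from $q(P)$ and $G/H$. It is flat because
$q_*D=(\#H)D'$. So we may assume that the orbit of $P$ is free and that
$n\ge3$.

Choose a faithful character $\chi$, and put $\psi=\chi^{-1}\neq\chi$. The
support of $D_\chi$ is the orbit $GP$. By \eqref{eq:conj}, the inequality
\eqref{eq:range} holds with $k=1$, so Proposition \ref{prop:CdF} applies.
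Part (1) shows that $GP(t)$ is the full preimage under $\varphi_t$ of a
free orbit in $Y$. Both orbits have $n$ points. Hence
\[
\varphi_t^*\bigl(\varphi_t(\gamma P(t))\bigr)
=(\deg\varphi_t)\,\gamma P(t)\qquad(\gamma\in G),
\]
and so $D_t\in\varphi_t^*\Div^0(Y)\otimes\Q$.
\end{proof}

\subsection{Superelliptic curves}
For the rest of this section, $X_t$ is the superelliptic curve of type
$(n,m)$ given by
\[
y^n=f(x,t)=\prod_{i=1}^m\bigl(x-e_i(t)\bigr).
\]
The group $G=\mu_n$ acts on $y$, and
\begin{equation}\label{eq:D}
D=P_1+\dots+P_k-kO
\end{equation}
is flat. The sections $P_\alpha$ may be repeated.

After shrinking $\Delta$, each $P_\alpha$ is either fixed by $G$ or has a
free orbit on every fibre. In the first case $P_\alpha-O$ is an invariant
divisor whose class is torsion, and we remove it from $D$. So we assume
that $P_\alpha=(x_\alpha(t),y_\alpha(t))$ with $y_\alpha$ nowhere zero.
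Shrinking again, we also assume that any two of the $x_\alpha$ agree
everywhere or nowhere, and likewise for the $y_\alpha$.

For $0<j<n$, let $\chi_j$ be the type of $y^{-j}$, and put
$\Omega_j=\Omega_{\chi_j}$. There are $r=m+1$ branch points. The number
$a_i(\chi_j)$ equals $1-j/n$ at a root of $f$ and $jm/n-\fl{jm/n}$ at
infinity. Therefore
\begin{equation}\label{eq:delta}
\delta(\chi_j)=m-\fl{jm/n}.
\end{equation}

\begin{corollary}\label{cor:x}
If $1\le k\le m-\fl{m/p}-\fl{2m/p}$, then, after shrinking $\Delta$, the
divisor $D$ is a sum of divisors that come from fixed curves.
\end{corollary}

\begin{proof}
The hypothesis forces $p\neq2$. For each $n'\mid n$, let $q$ be the
quotient map onto $y^{n'}=f$. The sum of the $D_\chi$ over the characters
of order $n'$ is $(n'/n)\,q^*(q_*D)^\new$. It suffices to show that each
of these sums comes from a fixed curve.

For $n'=1$ the sum is invariant. Let $n'>1$, so that $n'$ is odd and
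$n'\ge p$. The divisor $q_*D$ is flat and meets at most $k$ free orbits.
On the quotient curve, the characters $\chi_1$ and $\chi_2$ are distinct
and faithful. By \eqref{eq:delta}, the right side of \eqref{eq:range} for
this pair is $m-\fl{m/n'}-\fl{2m/n'}$, which is at least $k$. By
Propositions \ref{prop:wedge} and \ref{prop:CdF}, the divisor
$(q_*D)^\new$ is zero or comes from a fixed curve.
\end{proof}

The two remaining cases need an explicit formula for $\Omega_j$.

\begin{lemma}\label{lem:explicit}
For $0<j<n$ we have
\begin{equation}\label{eq:Theta}
n\,y^j\Omega_j=\Theta_j:=
\sum_{\alpha=1}^k y_\alpha^{\,j}\,d\log(x-x_\alpha)+A_j\,dx+B_j\,dt,
\end{equation}
where $A_j$ and $B_j$ are polynomials in $x$, holomorphic in $t$, with
\[
\deg A_j<\fl{jm/n},\qquad\deg B_j\le\fl{jm/n}.
\]
Moreover, $\Theta_j$ restricts to zero on each curve $x=e_i(t)$.
\end{lemma}

\begin{proof}
The form $ny^j\Omega_j$ is invariant, so it descends to
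$\P^1\times\Delta$.

Near a point with $y=0$, the form $ny^j\Omega_j$ is holomorphic in the
coordinates $(y,t)$ and is divisible by $y$. It therefore descends to a
holomorphic form whose restriction to $x=e_i(t)$ is zero.

The term $P_\alpha$ of $D$ contributes $\chi_j(\gamma)^{-1}/n$ to the
residue of $\Omega_j$ along $\gamma^{-1}P_\alpha$. On that section $y^j$
equals $\chi_j(\gamma)\,y_\alpha^{\,j}$. Hence subtracting the
logarithmic terms of \eqref{eq:Theta} from $ny^j\Omega_j$ leaves a form
$A_j\,dx+B_j\,dt$ that is holomorphic on $\C\times\Delta$.

Along $O$ we use coordinates $(z,t)$ with $x=z^{-n}$. The section $O$ is
fixed by $G$, so it does not occur in $D_{\chi_j}$. Thus $\Omega_j=du$
locally, with $u$ holomorphic of type $\chi_j$. Such a function is
divisible by $z^{jm-n\fl{jm/n}}$. Since $y^j$ has a pole of order $jm$,
we get
\[
y^j\Omega_j=x^{\fl{jm/n}}\Bigl(u_1\frac{dx}x+u_2\,dt\Bigr)
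\]
with $u_1$ and $u_2$ bounded near $x=\infty$. The bounds on the degrees
follow.
\end{proof}

\subsection{Large exponent}

\begin{proposition}\label{prop:y}
If $k\le\fl{n/m}$, then $D$ is a sum of divisors that come from fixed
curves.
\end{proposition}

\begin{proof}
Since $m\ge2$ is prime to $n$, we have $km<n$. For $1\le j\le k$, Lemma
\ref{lem:explicit} shows that $A_j=0$ and that $B_j$ does not depend on
$x$. Restricting \eqref{eq:Theta} to $x=e_i(t)$ and to $x=e_1(t)$, and
subtracting, we obtain
\[
\sum_{\alpha=1}^k y_\alpha^{\,j}\,
\frac d{dt}\log\frac{e_i-x_\alpha}{e_1-x_\alpha}=0
\qquad(1\le i\le m,\ 1\le j\le k).
\]
There are at most $k$ distinct functions among the $y_\alpha$, and none
of them vanishes. Let $c=c(t)$ be one of them. By Vandermonde's
determinant, the function
\[
R:=\prod_{y_\alpha=c}\frac{x-x_\alpha}{e_1-x_\alpha}
\]
is constant on each curve $x=e_i(t)$.

The function $F:=f/c^n$ vanishes on these curves. It equals $1$ on each
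curve $x=x_\alpha(t)$ with $y_\alpha=c$. Write
\[
dF\wedge d\log R=W\,dx\wedge dt,\qquad
W=\frac{\partial F}{\partial x}\frac{\partial\log R}{\partial t}
-\frac{\partial F}{\partial t}\frac{\partial\log R}{\partial x}.
\]
Because $F$ is constant along the zeros of $R$, the function $W$ has no
pole there. So $W$ is a polynomial in $x$, and its growth at infinity
gives $\deg W\le m-1$. It vanishes at $e_1,\dots,e_m$, since $F$ and $R$
are both constant on the curves $x=e_i(t)$. Hence $W=0$.

As $F=(y/c)^n$, we get $d(y/c)\wedge dR=0$. Lemma \ref{lem:dependent}
provides a curve $Y$ and maps $\varphi_t:X_t\to Y$ through which $y/c$
and $R$ factor. The divisor $\sum_{y_\alpha=c}P_\alpha$ is the part of
the divisor of zeros of $R$ that lies in the fibre $y/c=1$. It is
therefore a pull-back under $\varphi_t$. So is $mO$, which is the polar
divisor of $y/c$. Thus $\sum_{y_\alpha=c}(P_\alpha-O)$ comes from a fixed
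curve. Summing over the distinct $c$ gives $D$.
\end{proof}

\subsection{Points in general position}
Recall the integer $\ell$ from \eqref{eq:k}.

\begin{proposition}\label{prop:general}
Let $n\ge5$ be prime. Suppose that, for every $t$, the points
$P_\alpha(t)$ impose $k$ independent conditions on the span of the
$x^iy^j$ with $ni+mj\le\ell$. Then $D$ is a sum of divisors that come
from fixed curves.
\end{proposition}

\begin{proof}
Since $n$ is prime, $D-D^\new$ is invariant. By Proposition
\ref{prop:CdF} it suffices to show that $\Omega_1\wedge\Omega_2=0$. We
fix $t$ and work along the fibre $X_t$.

Put $m'=\lceil m/2\rceil$. As $2m'+1>m$, there are polynomials $A$ and
$B$, not both zero, with
\[
\deg A<m',\qquad\deg B\le m',\qquad
A(e_i)\frac{de_i}{dt}+B(e_i)=0\quad(1\le i\le m).
\]
The form $\theta=A\,dx+B\,dt$ is invariant, and it annihilates the
tangent line of each curve $x=e_i(t)$. Define a differential $\eta$ on
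$X_t$ by
\[
y^{1-n}\,\Omega\wedge\theta=\eta\wedge dt .
\]

We determine its singularities. Near a point with $y=0$, the form
$\theta$ is a holomorphic combination of $d(x-e_i)$ and $(x-e_i)\,dt$.
Both are divisible by $y^{n-1}$, so $\eta$ is holomorphic there. Near
$O$, the forms $\Omega$ and $z^{nm'}\theta$ have at most logarithmic
poles. So the order of $\eta$ at $O$ is at least
\[
m(n-1)-nm'-1=\ell .
\]
Elsewhere $\eta$ is holomorphic, except for at most simple poles at the
$P_\alpha$.

The function $x^iy^j$ has a pole of order $ni+mj$ at $O$ and no other
pole. The residue theorem gives
\[
\sum_{\alpha}x_\alpha^{\,i}\,y_\alpha^{\,j}\,\Res_{P_\alpha}\eta=0
\qquad(ni+mj\le\ell).
\]
By the hypothesis, all these residues vanish. Hence $\Omega\wedge\theta$
has no pole on $X_t\setminus\{O\}$, and neither do its components
$\Omega_j\wedge\theta$.

It follows from Lemma \ref{lem:explicit} that
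$\Theta_j\wedge\theta=W_j(x)\,dx\wedge dt$, where $W_j$ is a polynomial
of degree at most $\fl{jm/n}+m'-1$. For $j=1,2$ this bound is less than
$m$, because $n\ge5$. The polynomial $W_j$ vanishes at each $e_i$, since
$\Theta_j$ and $\theta$ annihilate the same tangent line there. Therefore
$W_1=W_2=0$. Both $\Omega_1$ and $\Omega_2$ are thus proportional to
$\theta$ along $X_t$, and their wedge product vanishes.
\end{proof}

\section{End of the proof}\label{sect:end}

\subsection{Proof of the height inequality}
We prove Theorem \ref{thm:height}. By Proposition \ref{prop:rigid}, it is
enough to obtain all admissible classes in genus $g$ as values of
finitely many rigid sections of relative Jacobians.

\paragraph{{\bf Case (I)}}
The order $n$ of $G$ and the number $r$ of branch points are bounded in
terms of $g$. The curve $X$ has an equation
\[
y^n=\prod_{i=1}^r(x-b_i)^{m_i},\qquad 0<m_i<n,\quad n\mid m_1+\dots+m_r,
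\]
in which $G$ acts on $y$. For each of the finitely many possible
$(n;m_1,\dots,m_r)$, these curves form a smooth projective family over
the space of distinct $b_1,\dots,b_r$. Let $T$ be the open subset of its
total space formed by the points $P$ with $\#GP\ge3$. Put
$s=[(2g-2)P-K_X]$.

By the Riemann--Hurwitz formula, $nK_X$ is linearly equivalent to $2g-2$
times a fibre of $X\to\P^1$. Hence
\begin{equation}\label{eq:canonical}
ns=(2g-2)\Bigl[nP-\sum_{\gamma\in G}\gamma P\Bigr].
\end{equation}
If $s$ is flat along an arc, then so is the divisor on the right.
Corollary \ref{cor:onepoint} and the remark after Definition
\ref{def:fixed} show that $s$ is rigid.

\paragraph{{\bf Case (II)}}
There are finitely many types $(n,m)$ of genus $g$, and over $\Qb$ we may
take $f$ monic. Let $T$ be the $k$-th fibre power of the family
$y^n=\prod_i(x-e_i)$ over the space of distinct $e_1,\dots,e_m$. Put
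$s=[P_1+\dots+P_k-kO]$.

Take an arc along which $s$ is flat, and make the reductions described
after \eqref{eq:D}. If no point remains, then $s$ is torsion on the arc.
If one point remains, Corollary \ref{cor:onepoint} applies, because $nO$
is linearly equivalent to $\sum_\gamma\gamma P_1$. The two other ranges
in \eqref{eq:k} are covered by Corollary \ref{cor:x} and Proposition
\ref{prop:y}. So $s$ is rigid.

\paragraph{{\bf Case (III)}}
Here $k\le\nu(n,m)$. The condition on the points defines a Zariski open
subset of the $k$-th fibre power, and it is preserved when some points
are removed. On this subset $s$ is rigid by Proposition
\ref{prop:general}. \qed

\subsection{Proof of uniform boundedness}
Gaudron and R\'emond \cite{GR} have shown that there is a constant
$c_0=c_0(g)$ such that
\begin{equation}\label{eq:GR}
\#B(L')_\tors\le\bigl(c_0\,[L':\Q]\max\{1,h(B)\}\bigr)^{c_0}
\end{equation}
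for every abelian variety $B$ of dimension at most $g$ over a number
field $L'$. We also use a theorem of Silverberg \cite{SilHom}: every
homomorphism between two abelian varieties over a number field is defined
over the field generated by their $3$-torsion points.

Let $a\in J(L)$ be an admissible torsion class. Theorem \ref{thm:height}
gives an abelian subvariety $B$ with $Ma\in B$ and $h(B)\le C$. It is the
image of an endomorphism of $J$, so it is defined over $L'=L(J[3])$. We
have $[L':\Q]\le3^{4g^2}d$ and $Ma\in B(L')_\tors$. By \eqref{eq:GR}, the
order of $a$ is at most $M(3^{4g^2}c_0Cd)^{c_0}$. This proves Theorem
\ref{thm:main} (1). \qed

\subsection{Proof of the lower bound}
Let $a\in J(L)$ be admissible with $\Z a$ Zariski dense. Then $B=J$ in
\eqref{eq:main}. If $h(J)\ge2C$, we obtain $\hh(a)\ge h(J)/(2C)$.

Suppose that $h(J)<2C$. Principally polarized abelian varieties of
dimension $g$ and bounded Faltings height over number fields of degree
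$d$ fall into finitely many isomorphism classes over $\Qb$
\cite[\S3]{Faltings}. Fix a model $A$ over a number field for each class.
By Silverberg's theorem, an isomorphism $J\cong A$ is defined over a
field whose degree is bounded in terms of $g$ and $d$. So $a$ becomes a
non-torsion point of bounded degree on one of these finitely many $A$. By
Northcott's theorem, $\hh(a)$ is bounded below by a positive number that
depends only on $g$ and $d$. This proves Theorem \ref{thm:main} (2). \qed

\section{Sharpness and an application}\label{sect:compl}

\subsection{Torsion of large order on triple covers}
The following result shows that Theorem \ref{thm:main} (1) is an
arithmetic statement, as Merel's theorem is.

\begin{proposition}\label{prop:orders}
Let $g\ge2$. For every sufficiently large $N$, there are a cyclic triple
cover $X\to\P^1$ of genus $g$ over $\Qb$ and an unramified point
$P\in X(\Qb)$ such that $[(2g-2)P-K_X]$ has order exactly $N$.
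\end{proposition}

\begin{proof}
Take a family as in Case (I) with $n=3$ and $r=g+2$, and fix
$(b_1,b_2,b_3)=(0,1,2)$. The resulting variety $T$ is smooth and
irreducible of dimension $g$, and its section $s$ is rigid.

Suppose that the Betti map of $s$ has rank less than $2g$ everywhere.
Lemma \ref{lem:arc} gives a non-constant arc through a generic point
along which $s$ is flat. At a generic point of $T$, the point $P$ is
transcendental over the field of definition of $X$. Since the image of
$X$ lies in no torsion translate of a proper abelian subvariety, $\Z s$
is Zariski dense in $J$ there. By rigidity, $J$ is then a quotient of a
fixed $A_0$ for uncountably many $t$.

By Torelli's theorem, the corresponding curves lie in countably many
isomorphism classes. Each class occurs for only finitely many $(b_i)$, so
$(b_i)$ is constant on the arc. A flat section of a constant family is
constant, so $P$ is constant too. This is a contradiction.

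Hence the Betti map is a local diffeomorphism at some point, and its
image in $\R^{2g}/\Z^{2g}$ contains a ball. For large $N$ this ball
contains a point of order exactly $N$. The corresponding point of $T$ is
isolated in the subvariety $Ns=0$, so it is defined over $\Qb$.
\end{proof}

\begin{example}
One cannot replace $B$ by $J$ in Theorem \ref{thm:height}. For $m>n$
coprime, consider
\[
X_\lambda:\ y^n=(1+\lambda x)^n+x^m,\qquad P=(0,1).
\]
The function $y-1-\lambda x$ has divisor $m(P-O)$, so $\hh([P-O])=0$. The
curves $X_\lambda$ vary in moduli, so their Faltings heights are
unbounded. Here one takes $B=0$.
\end{example}

\begin{remark}
The exclusion of double covers is already visible in genus one. A point
of order $N>M$ on an elliptic curve $E$ would force $B=E$ in
\eqref{eq:main}, but $h(E)$ is unbounded on $X_1(N)(\Qb)$.
\end{remark}

\subsection{The Pell equation for $n$-th roots}
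The units of $L[x,\sqrt f]$ correspond to the solutions of Abel's
equation $A^2-fB^2\in L^\times$. For $\deg f\ge6$, no bound is known for
the degree of the smallest solution in terms of $\deg f$ and $[L:\Q]$.
For roots of odd prime order we obtain such a bound. When $n=3$, the
equation in question is $A^3+fB^3+f^2C^3-3fABC\in L^\times$.

\begin{corollary}\label{cor:pell}
Let $n$ be an odd prime and let $m>3$ be a multiple of $n$. There is a
constant $C=C(m)$ with the following property. Let $L$ be a number field
of degree $d$, and let $f\in L[x]$ be monic and separable of degree $m$.
If the ring $L[x,y]/(y^n-f)$ has a non-constant unit, then it has one
whose degree, as a function on the curve $y^n=f$, is at most $Cd^C$.
\end{corollary}

\begin{proof}
The curve has genus $g=(n-1)(m-2)/2\ge2$. Its points at infinity form one
free orbit of $G=\mu_n$, and one of them, say $P$, is $L$-rational.

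The divisors of degree zero with rational coefficients that are supported
on this orbit form an irreducible $\Q[G]$-module. The divisor of a
non-constant unit is a non-zero principal element of that module. So
every integral element of it has torsion class. This applies in
particular to the $L$-rational divisor $E=nP-\sum_\gamma\gamma P$.

By \eqref{eq:canonical}, the class $[(2g-2)P-K_X]$ is torsion. If its
order is $N$, then $(2g-2)NE$ is the divisor of a function over $L$. This
function is a unit of the ring, and its degree is $(n-1)(2g-2)N$. Theorem
\ref{thm:main} (1) bounds $N$.
\end{proof}

\end{document}
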